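\documentclass[12pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\snr}{\mathsf{SNR}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the $K$-user Gaussian Interference Channel without Codebook Knowledge: One Channel Use Nearly Achieves Capacity for All Channel Gains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Schemes for interference networks often require a receiver to decode interfering codewords, or sums of them, and therefore to know codebooks other than its own. This work considers the $K$-user Gaussian Interference Channel (G-IC) with $M$ antennas per node in which every receiver is \emph{oblivious} of all interfering codebooks, and asks how much of the capacity region survives.
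It is shown that for every $K$, $M$ and $\eps>0$ there is a constant $c$ with the following property. For \emph{every} channel matrix and every rate tuple $(R_1,\ldots,R_K)$ in the capacity region of the classical G-IC, each user $i$ can send $(1-\eps)R_i-c$ bits in a \emph{single} channel use, with error probability at most $\eps$. Hence i.i.d.\ discrete inputs, with interference treated as noise and no time sharing, achieve all but a vanishing fraction of each user's rate as that rate grows. No outage set is removed, the gains need not be generic, and the links may have arbitrarily different strengths.
The main tool is a finite deterministic channel, built from the orders of magnitude of the integer polynomials in the gains, such that one use of the G-IC behaves like many uses of the finite channel. The tool also shows that finitely many of these orders of magnitude determine the capacity region to within $\eps\log\snr$ bits, and that the generalized degrees of freedom region exists and is achieved by oblivious receivers for all channel coefficients and exponents.
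\end{abstract}

\section{Introduction}

Learning the codebooks of all interfering transmitters is a heavy requirement for a receiver in a large or changing network. Nodes that lack this knowledge are called \emph{oblivious}. They were modeled in \cite{sand,simeone} through randomized codebooks, which look like independent and identically distributed (i.i.d.) symbols to anyone who does not hold the codebook index. The basic question is how much rate such nodes give up.

For the two-user G-IC, Dytso, Tuninetti and Devroye \cite{dtd} showed that one oblivious receiver costs at most $3.34$ bits per user in the symmetric case, provided that the interfering input has a suitable discrete component. They left open the case in which both receivers are oblivious. In \cite{foe} they proved that Treating Interference as Noise (TIN) at both receivers is optimal to within a constant or a doubly logarithmic gap, the latter outside an outage set of gains. Qiu, Huang and Yuan \cite{qiu} obtained a constant gap for the real-valued two-user channel with purely discrete inputs. These works compare an explicit scheme with the outer bound of \cite{etw}, which is known to be almost tight.

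With three or more users no such benchmark is available in general. Approximate capacity results cover special classes, such as very weak interference \cite{geng}, many-to-one and one-to-many channels \cite{bpt}, and symmetric channels outside an outage set \cite{oen}. For a \emph{fixed} matrix and a Signal to Noise Ratio (SNR) tending to infinity, almost every single-antenna channel has $K/2$ Degrees of Freedom (DoF) \cite{motahari}, while fully connected channels with rational gains have fewer \cite{eo}. The results closest to ours are those of Wu, Shamai and Verd\'u \cite{wsv} and of Stotz and B\"olcskei \cite{sb}. They give a single-letter DoF formula for almost all scalar and vector channels, respectively, which shows that TIN is DoF optimal for those channels.

These DoF results do not answer our question, for three reasons: 1) they leave out a set of matrices; 2) the SNR at which they take effect depends on the matrix, so they give no guarantee over all channels at any finite SNR; and 3) they describe links of comparable strength only. Nor can one hope to proceed through an exact formula, since the sum-capacity of a G-IC with rational gains and a fixed number of users can be uncomputable \cite{wyd}. We therefore do not evaluate an outer bound. We start from an arbitrary code, of arbitrary length, and turn it into a modulation for one channel use.

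We are not the first to compare Gaussian and deterministic channels. The linear model of \cite{adt} is accurate for two users \cite{bt}, but it keeps only the strengths of the links. The lower triangular model of \cite{nma} keeps the digits of the gains, and its solution transfers to the Gaussian X-channel outside an outage set. The discrete superposition model of \cite{ak} is accurate for all gains, but its alphabets grow with the SNR, so it does not bound the block length that good codes need. The model used here has alphabets that stay fixed as the SNR grows. Its construction borrows the monomial signal directions of \cite{cj,motahari} and the idea, used in \cite{wsv}, of placing a block of symbols in the digits of one real number. It also uses a random projection argument in the spirit of \cite{marstrand}, and Ruzsa's covering argument and Bohr sets from additive combinatorics \cite{tv}.

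The channel model is given in Section~\ref{sec:model}. The contributions are the following.
\begin{enumerate}
\item In Section~\ref{sec:tool} we associate a finite deterministic channel with any sequence of G-ICs, after passing to a subsequence. Proposition~\ref{prop:outer} in Section~\ref{sec:outer} shows that no code for the G-IC does much better than this channel. Proposition~\ref{prop:inner} in Section~\ref{sec:inner} shows that one use of the G-IC emulates a long code for it.

\item In Section~\ref{sec:high}, Theorem~\ref{thm:high} shows that the normalized capacity region converges to a limit that depends only on the orders of magnitude of the integer polynomials in the gains. Corollary~\ref{cor:gdof} concludes that oblivious receivers lose no generalized DoF (gDoF), whatever the coefficients. Corollary~\ref{cor:finite} shows that finitely many polynomials suffice for a given accuracy.

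\item In Section~\ref{sec:finite} we prove the main result, Theorem~\ref{thm:main}: for any achievable $(R_1,\ldots,R_K)$, one channel use carries $(1-\eps)R_i-c(K,M,\eps)$ bits for each user, uniformly over all channel matrices. Corollary~\ref{cor:tin} gives the same guarantee for TIN and for oblivious receivers.
\end{enumerate}
Section~\ref{sec:concl} discusses what remains open. Two proofs are deferred to the Appendices.

\section{Channel Model}\label{sec:model}

\subsection{Notation}
\begin{itemize}
\item Logarithms are in base 2, and $\log 0=-\infty$.
\item $[a:b]$ is the set of integers from $a$ to $b$, and $[x]^+:=\max(x,0)$.
\item $\|\cdot\|$ is the largest absolute entry of a vector or matrix, and $d_{\rm H}$ is the Hausdorff distance in this norm.
\item $\langle x\rangle$ is the distance from $x\in\mathbb{R}$ to the nearest integer.
\end{itemize}

\subsection{The $K$-user G-IC with Oblivious Receivers}
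The input/output relationship is
\begin{align}
Y_i=\sum_{j=1}^K \bH_{ij}X_j+Z_i,\qquad i\in[1:K],
\end{align}
where $\bH_{ij}\in\mathbb{R}^{M\times M}$ is constant and known to all nodes, and $Z_i$ is a standard Gaussian vector, i.i.d.\ over time. Every codeword has average energy at most one per channel use, so the SNRs are absorbed in the gains. The $KM\times KM$ matrix with blocks $\bH_{ij}$ is $\bH$, and its entry from transmit antenna $q$ to receive antenna $p$ is $h_{pq}$. Complex channels are covered by doubling $M$, and unequal numbers of antennas by adding zero rows and columns.

The messages are independent and uniform, and receiver $i$ wants message $i$. We write $\cC(\bH)$ for the classical capacity region under the average error criterion \cite{egk}.

Following \cite{sand,simeone,dtd}, in the oblivious model transmitter $j$ selects its codebook through an independent random index that is revealed to receiver $j$ only. Averaged over the index and the message, the codeword must be i.i.d.\ given a time sharing sequence. The resulting capacity region is $\cC_{\rm OR}(\bH)$. Finally, let
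\begin{align}
\mathcal{R}_{\rm TIN}(\bH):=\bigcup\big\{R:\ 0\le R_i\le I(X_i;Y_i),\ i\in[1:K]\big\},
\end{align}
where the union is over independent, finitely supported inputs with $\|X_j\|\le 1/M$. No convex hull is taken. Random i.i.d.\ codebooks achieve this region without knowledge of the interfering codebooks, and the indices of a randomized code can be fixed without increasing its error probability. Hence
\begin{align}
\mathcal{R}_{\rm TIN}(\bH)\subseteq\cC_{\rm OR}(\bH)\subseteq\cC(\bH).\label{eq:incl}
\end{align}

We use two standard facts.
\begin{itemize}
\item[F1)] On a memoryless interference channel with finite alphabets, for any independent input blocks $U_1,\ldots,U_K$ of length $n$ with output blocks $V_1,\ldots,V_K$, the rates $I(U_i;V_i)/n$ are in the capacity region. This follows by random coding over blocks \cite{egk}.
\item[F2)] If some users are deleted and some cross blocks $\bH_{ij}$, $i\ne j$, are set to zero, the remaining users can keep their rates. Indeed, each receiver can add an independent copy of the missing interference.
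\end{itemize}

\subsection{Modulations}
A \emph{modulation} for a set $S\subseteq[1:K]$ of users is a code of block length one. It consists of finite message sets $\cM_j$ and mappers $x_j:\cM_j\to\mathbb{R}^M$ with $\|x_j(\cdot)\|\le1/M$, for $j\in S$. Its rates are $r_j:=\log|\cM_j|$. For a message tuple $m=(m_j)_{j\in S}$, the noiseless outputs are
\[
y_i(m):=\sum_{j\in S}\bH_{ij}x_j(m_j),\qquad i\in S.
\]
The modulation is \emph{$(\rho,\eta)$-separated} if there is a set $\cG$ of \emph{good} tuples, containing at least a fraction $1-\eta$ of all tuples, such that
\begin{align}
\|y_i(m)-y_i(m')\|\ge\rho\quad\text{whenever } i\in S,\ m,m'\in\cG,\ m_i\ne m_i'.\label{eq:sep}
\end{align}
A sequence of modulations is \emph{reliable} if they are $(\rho_t,\eta_t)$-separated with $\rho_t\to\infty$ and $\eta_t\to0$.

\begin{lem}\label{lem:fano}
For a $(\rho,\eta)$-separated modulation for $[1:K]$, the probability $P_e$ that some receiver errs is at most $\eta+4KM/\rho^2$. Moreover, uniform messages give $I(X_i;Y_i)\ge(1-P_e)r_i-1$.
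\end{lem}
\begin{IEEEproof}[Proof of Lemma~\ref{lem:fano}]
Receiver $i$ finds the $m'\in\cG$ that minimizes $\|Y_i-y_i(m')\|$ and outputs $m'_i$. By \eqref{eq:sep} it is correct if $m\in\cG$ and $\|Z_i\|<\rho/2$. Chebyshev's inequality gives the first claim, and Fano's inequality the second.
\end{IEEEproof}

\section{Discrete Inputs: Main Tool}\label{sec:tool}

\subsection{Exponents of a Sequence of Channels}
Let $\cP$ be the set of polynomials with integer coefficients in the variables $z_{pq}$, $p,q\in[1:KM]$. We write $f(\bH)$ for the value of $f$ at $z_{pq}=h_{pq}$. A sequence $(\bH_t,L_t)$ with $L_t\to\infty$ is \emph{regular} if the \emph{exponent}
\begin{align}
\nu(f):=\lim_{t\to\infty}\frac{\log|f(\bH_t)|}{L_t}\in[-\infty,\infty)\label{eq:nu}
\end{align}
exists for every $f\in\cP$. One may think of $L_t$ as $\frac12\log\snr$.

Regularity is not a restriction on the gains. Since $\cP$ is countable, \emph{every} sequence with $L_t\to\infty$ and $\|\bH_t\|\le2^{O(L_t)}$ has a regular subsequence. From \eqref{eq:nu} we have
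\begin{align}
\nu(f+g)\le\max(\nu(f),\nu(g)),\qquad \nu(kf)=\nu(f)\ \ (k\in\mathbb{Z}\setminus\{0\}),\qquad\nu(1)=0.\label{eq:ultra}
\end{align}
The function $2^\nu$ is a multiplicative seminorm of the kind studied in \cite{berk}, but only \eqref{eq:ultra} is needed here.

Throughout Sections~\ref{sec:tool}--\ref{sec:inner} we fix a regular sequence and $\eps\in(0,1/10)$, and we set
\begin{align}
\delta:=\eps^2,\qquad A:=1+\max_{p,q}[\nu(z_{pq})]^+ .
\end{align}
Thus $\|\bH_t\|\le2^{AL_t}$ for large $t$. We usually drop the index $t$. The terms $o(\cdot)$ and $O(\cdot)$ refer to $t\to\infty$ and do not depend on the transmitted symbols.

Let $\cP_D$ be the group of polynomials in $\cP$ of degree at most $D$. We call a $\mathbb{Z}$-basis of $\cP_D$ \emph{adapted} if the exponent of every nonzero polynomial equals the largest exponent among the basis elements that appear in it with a nonzero coefficient.

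\begin{lem}\label{lem:basis}
Every $\cP_D$ has an adapted basis. Let $w_D$ be the number of its elements with finite exponent. Then $1\le w_D\le w_{D+1}\le(1+\eps)w_D$ for some $D$.
\end{lem}
\begin{IEEEproof}[Proof of Lemma~\ref{lem:basis}]
By \eqref{eq:ultra}, the sets $\{f\in\cP_D:\nu(f)\le s\}$, $s\in[-\infty,\infty)$, form a chain of subgroups with torsion-free quotients. Two of them with the same rank coincide, so the chain is finite, and its successive quotients are free. Choose a basis of the smallest subgroup and extend it along the chain. Every subgroup in the chain is then spanned by a part of the basis, which is the adapted property.

The number $w_D$ is the rank of $\cP_D$ modulo the polynomials of exponent $-\infty$. It is nondecreasing in $D$, it is at least one because $\nu(1)=0$, and it is at most $(D+1)^{(KM)^2}$. It therefore cannot grow by a factor larger than $1+\eps$ at every step.
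\end{IEEEproof}

\subsection{A Finite Deterministic Channel}
Fix $D$ as in Lemma~\ref{lem:basis}. Let $e_1,\ldots,e_w$ and $e'_1,\ldots,e'_{w'}$ be the elements of finite exponent in adapted bases of $\cP_D$ and $\cP_{D+1}$, respectively. There are integers $b^{pq}_{lk}$ such that
\begin{align}
z_{pq}e_k=\sum_{l=1}^{w'}b^{pq}_{lk}e'_l+\phi_{pqk},\qquad \nu(\phi_{pqk})=-\infty.\label{eq:mult}
\end{align}
Choose integers $B\ge1$ and $Q\ge2$ with
\begin{align}
B\ge\max_{p,l}\sum_{q,k}|b^{pq}_{lk}|,\qquad \log(4BQ+1)\le(1+\eps)\log Q.\label{eq:BQ}
\end{align}

The channel carries integer digits in finitely many \emph{slots}.
\begin{itemize}
\item An \emph{input slot} is a pair $(s,k)\in\delta\mathbb{Z}\times[1:w]$ whose \emph{level} $s+\nu(e_k)$ lies in $(-A,-\delta]$. Let $\mathcal{S}$ be the finite set of values of $s$ that occur.
\item An \emph{output slot} is a pair $(s,l)\in\mathcal{S}\times[1:w']$ whose level $s+\nu(e'_l)$ is positive. It is \emph{observed} if its level exceeds $3\eps$.
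\end{itemize}
In one use of the finite channel, transmit antenna $q$ places a digit $u_q(s,k)\in[-Q:Q]$ in each input slot. For receive antenna $p$, $s\in\mathcal{S}$ and $l\in[1:w']$, put
\begin{align}
v_p(s,l):=\sum_{q}\ \sum_{k:\,(s,k)\text{ is an input slot}}b^{pq}_{lk}\,u_q(s,k)\ \in[-BQ:BQ].\label{eq:finite}
\end{align}
Receiver $i$ obtains the digits $v_p(s,l)$ in the observed slots of its $M$ antennas.

This is a memoryless $K$-user interference channel with finite alphabets. It depends on $\nu$ and $\eps$ only, and in particular \emph{not on $t$}. Its capacity region $\cC_\eps$ is compact, convex, and closed under decreasing the rates. Define
\begin{align}
\kappa:=\frac{(1-\eps)\delta}{w'\log(4BQ+1)},\qquad \ell:=\lfloor\kappa L\rfloor,\qquad \cD_\eps:=\kappa\,\cC_\eps.\label{eq:kappa}
\end{align}
We will show that one use of the G-IC is approximately $\ell$ uses of the finite channel.

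\subsection{From Digits to Signals}
Let $\theta_{s,\tau}\in[0,1]$, for $s\in\mathcal{S}$ and $\tau\in[1:\ell]$, be numbers common to all antennas. For integer arrays $u$ and $v$ indexed by a slot and by $\tau$, define the linear maps
\begin{align}
\Phi(u)&:=\sum_{\tau=1}^\ell\ \sum_{\text{input slots }(s,k)}\theta_{s,\tau}\,2^{sL}e_k(\bH)\,u(s,k,\tau),\\
\Psi(v)&:=\sum_{\tau=1}^\ell\ \sum_{\text{output slots }(s,l)}\theta_{s,\tau}\,2^{sL}e'_l(\bH)\,v(s,l,\tau).
\end{align}
Each sum has $O(L)$ terms, and a bounded digit at level $\lambda$ contributes at most $2^{(\lambda+o(1))L}$. If the arrays $u_q$ have entries in $[-Q:Q]$, and $v_p$ is computed from them by \eqref{eq:finite} for each $\tau$, then
\begin{subequations}
\begin{align}
|\Phi(u_q)|&\le2^{(-\delta+o(1))L},\label{eq:amp}\\
\Big|\sum_qh_{pq}\Phi(u_q)-\Psi(v_p)\Big|&\le2^{o(L)}.\label{eq:commute}
\end{align}
\end{subequations}
To see \eqref{eq:commute}, substitute \eqref{eq:mult}. The difference consists of terms of level at most zero and of terms containing some $\phi_{pqk}(\bH)$.

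The next lemma says that the digits can be read back from the signals. The randomness in its proof lies in the numbers $\theta_{s,\tau}$, which the designer chooses, and not in the gains. This is why no outage set appears.

\begin{lem}\label{lem:sep}
For all large $t$ the numbers $\theta_{s,\tau}$ can be chosen so that the following holds for every integer array $\Delta$ with entries in $[-2BQ:2BQ]$.
\begin{enumerate}
\item If $\Delta$ is indexed by the output slots and is nonzero in an observed slot, then $|\Psi(\Delta)|\ge2^{\delta L}$.
\item If $\Delta$ is indexed by the input slots and is nonzero in a slot of level larger than $-A+3\eps$, then $|\Phi(\Delta)|\ge2^{(\delta-A)L}$.
\end{enumerate}
\end{lem}
\begin{IEEEproof}[Proof of Lemma~\ref{lem:sep}]
See Appendix~\ref{app:sep}.
\end{IEEEproof}

We fix such a choice from now on.

\section{Outer Bound}\label{sec:outer}
We first show that the signals $\Phi(u)$ are so numerous that \emph{any} input is close to one of them, up to an offset from a small set.

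\begin{lem}\label{lem:cover}
For all large $t$ there is a set $\mathcal{E}\subset[0,1]$ with $|\mathcal{E}|\le2^{8A\eps L}$ such that every $x\in\mathbb{R}$ can be written as
\begin{align}
x=\lfloor x\rfloor+\xi+\Phi(u)+\gamma,\label{eq:decomp}
\end{align}
where $\xi\in\mathcal{E}$, the array $u$ has entries in $[-Q:Q]$, and $|\gamma|\le2^{-AL}$.
\end{lem}
\begin{IEEEproof}[Proof of Lemma~\ref{lem:cover}]
Let $\mathcal{U}$ be the set of arrays with entries in $[0:Q-1]$ that vanish in the slots of level at most $-A+3\eps$. For each $k$, the number of input slots $(s,k)$ above that level is at least $(A-3\eps-\delta)/\delta-1\ge(A-4\eps)/\delta$. By Lemma~\ref{lem:basis}, \eqref{eq:BQ} and \eqref{eq:kappa},
\begin{align*}
\log|\mathcal{U}|\ge\frac{\ell w(A-4\eps)\log Q}{\delta}
\ge\frac{1-\eps}{(1+\eps)^2}(A-4\eps)L-O(1)\ge(A-7A\eps)L-O(1),
\end{align*}
where we used $(1-\eps)/(1+\eps)^2\ge1-3\eps$ and $A\ge1$.

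By part 2) of Lemma~\ref{lem:sep}, the intervals $[\Phi(u),\Phi(u)+2^{-AL})$, $u\in\mathcal{U}$, are disjoint. Their union $\mathcal{T}$ has measure at least $2^{-7A\eps L-O(1)}$, and by \eqref{eq:amp} it lies in $[-1,1]$ for large $t$.

Take a maximal set $\mathcal{E}\subset[0,1]$ for which the translates $\xi+\mathcal{T}$, $\xi\in\mathcal{E}$, are disjoint. They all lie in $[-1,2]$, so $|\mathcal{E}|\le2^{8A\eps L}$ for large $t$. By maximality, $x-\lfloor x\rfloor+\mathcal{T}$ meets $\xi+\mathcal{T}$ for some $\xi\in\mathcal{E}$. Hence $x-\lfloor x\rfloor=\xi+\Phi(u')-\Phi(u'')+\gamma$ with $u',u''\in\mathcal{U}$ and $|\gamma|\le2^{-AL}$. Take $u=u'-u''$.
\end{IEEEproof}

\begin{prop}\label{prop:outer}
For all large $t$, every $R\in\cC(\bH_t)$ satisfies
\[
\Big(\big[R_i/L_t-13KMA\eps\big]^+\Big)_{i\in[1:K]}\in\cD_\eps .
\]
\end{prop}
\begin{IEEEproof}[Proof of Proposition~\ref{prop:outer}]
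Fix a large $t$ and a decomposition \eqref{eq:decomp} for each real number. Consider a code of length $n$ and decompose every transmitted symbol.

Let $U_j$ collect the digit arrays of transmitter $j$. It is a function of $X_j^n$, so $U_1,\ldots,U_K$ are independent, and they form inputs for $n\ell$ uses of the finite channel. Let $V_i$ be the corresponding output of receiver $i$. Let $\Omega$ collect the integer parts and the offsets $\xi$ of all $nKM$ transmitted symbols.

An integer random variable with second moment $\sigma^2$ has entropy at most $\frac12\log(2\pi\mathrm{e}(\sigma^2+1/12))$. By the power constraint, $\lfloor x\rfloor^2\le2x^2+2$ and concavity, the integer parts have average entropy less than $4$ bits. Therefore
\begin{align}
H(\Omega)\le nKM(8A\eps L+4).\label{eq:side}
\end{align}
Next, we can write
\begin{align}
Y_i^n=F_i(V_i,\Omega)+W_i^n+Z_i^n,\qquad\|W_i^n\|\le2^{(3\eps+o(1))L},\label{eq:resid}
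\end{align}
for a deterministic function $F_i$. Here $F_i$ contains the contributions of the integer parts, of the offsets, and of the observed slots of $\Psi$. The residual $W_i^n$ is a function of the inputs. It contains the unobserved slots of $\Psi$, the error in \eqref{eq:commute}, and the terms $\sum_qh_{pq}\gamma_q$, which are at most $KM$ in modulus. We then have
\begin{align*}
I(X_i^n;Y_i^n)
&\stackrel{\rm a)}{\le}I(X_i^n;V_i)+H(\Omega)+I(X_i^n;Y_i^n|V_i,\Omega)\\
&\stackrel{\rm b)}{=}I(U_i;V_i)+H(\Omega)+I(X_i^n;Y_i^n|V_i,\Omega)\\
&\stackrel{\rm c)}{\le}I(U_i;V_i)+H(\Omega)+h(W_i^n+Z_i^n)-h(Z_i^n)\\
&\stackrel{\rm d)}{\le}I(U_i;V_i)+nKM(8A\eps L+4)+4nM\eps L\\
&\le I(U_i;V_i)+13nKMA\eps L,
\end{align*}
where the steps are justified by:
a) giving $(V_i,\Omega)$ to receiver $i$ and using the chain rule;
b) the Markov chain $X_i^n\to U_i\to V_i$, which holds because the inputs are independent, and the fact that $U_i$ is a function of $X_i^n$;
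c) \eqref{eq:resid} and the fact that conditioning reduces entropy, where in the negative term we condition on all the inputs; and
d) \eqref{eq:side} and the Gaussian bound on differential entropy.
The last two lines hold once $t$ exceeds a threshold that does not depend on the code.

By F1), the tuple $(I(U_i;V_i)/(n\ell))_i$ lies in $\cC_\eps$. Since $\ell\le\kappa L$, the tuple $(I(U_i;V_i)/(nL))_i$ lies in $\cD_\eps$. For a sequence of codes with vanishing error probability, Fano's inequality gives $nR_i\le I(X_i^n;Y_i^n)+o(n)$ as $n\to\infty$. The claim follows because $\cD_\eps$ is closed, and is closed under decreasing the rates.
\end{IEEEproof}

\section{Inner Bound}\label{sec:inner}

\begin{prop}\label{prop:inner}
For every $d\in\cD_\eps$ there is a reliable sequence of modulations for the channels $\bH_t$ with $r_{i,t}/L_t\to d_i$ for all $i$, and with peak amplitudes tending to zero.
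\end{prop}
\begin{IEEEproof}[Proof of Proposition~\ref{prop:inner}]
The finite channel does not depend on $t$, and $\ell\to\infty$. Since $d/\kappa\in\cC_\eps$, the finite channel has codes of length $\ell$ whose rates tend to $d/\kappa$ and for which the probability that some receiver errs tends to zero. Let $\cG$ be the set of message tuples that all receivers decode correctly.

On the G-IC, antenna $q$ sends the single real number $\Phi(u_q)$, where $u_q$ is its part of the codeword. The amplitudes tend to zero by \eqref{eq:amp}, and $r_i/L\to d_i$.

Let $m,m'\in\cG$ with $m_i\ne m'_i$. Receiver $i$ of the finite channel distinguishes the two tuples, so at one of its antennas $p$ the arrays $v_p$ and $v'_p$ differ in an observed slot. By part 1) of Lemma~\ref{lem:sep} and \eqref{eq:commute},
\[
\|y_i(m)-y_i(m')\|\ge2^{\delta L}-2^{o(L)}\to\infty .
\]
The sequence is therefore reliable.
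\end{IEEEproof}

\begin{rem}
Proposition~\ref{prop:outer} alone would only replace one unsolved capacity problem by another. What matters is that the finite channel stays fixed while the number $\ell$ of its uses grows. Whatever block length it needs in order to approach its capacity eventually fits into one symbol of the G-IC.
\end{rem}

\section{High SNR Performance}\label{sec:high}

\begin{thm}\label{thm:high}
Let $(\bH_t,L_t)$ be a regular sequence with exponents $\nu$. There is a compact convex set $\cD(\nu)$, which depends only on $\nu$, such that:
\begin{enumerate}
\item $\cC(\bH_t)/L_t\to\cD(\nu)$ in Hausdorff distance;
\item for every $d\in\cD(\nu)$ there is a reliable sequence of modulations with $r_{i,t}/L_t\to d_i$ for all $i$, and with peak amplitudes tending to zero.
\end{enumerate}
\end{thm}
\begin{IEEEproof}[Proof of Theorem~\ref{thm:high}]
By Proposition~\ref{prop:inner}, Lemma~\ref{lem:fano} and \eqref{eq:incl}, the distance from any $d\in\cD_\eps$ to $\cC(\bH_t)/L_t$ tends to zero. The convergence is uniform in $d$, because $\cD_\eps$ is compact and distance functions are $1$-Lipschitz. Together with Proposition~\ref{prop:outer}, this gives
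\begin{align}
\limsup_{t\to\infty}d_{\rm H}\big(\cC(\bH_t)/L_t,\ \cD_\eps\big)\le13KMA\eps.\label{eq:haus}
\end{align}
Hence the sets $\cD_\eps$ form a Cauchy family as $\eps\to0$. Their limit $\cD(\nu)$ is compact and convex, and it depends only on $\nu$ because they do. Part 1) now follows from \eqref{eq:haus}.

For part 2), choose $d^{(k)}\in\cD_{1/k}$, $k>10$, with $d^{(k)}\to d$. By Proposition~\ref{prop:inner} there is an increasing sequence $t_k$ such that for $t\ge t_k$ there is a $(k,1/k)$-separated modulation with amplitude at most $1/k$ and with normalized rates within $1/k$ of $d^{(k)}$. Use it for $t_k\le t<t_{k+1}$.
\end{IEEEproof}

The gDoF result of \cite{dtd} for two users now extends to all interference channels.

\begin{cor}[gDoF region]\label{cor:gdof}
Let $h_{pq}=g_{pq}\snr^{\alpha_{pq}/2}$, where $g_{pq}$ and $\alpha_{pq}$ are arbitrary fixed real numbers. As $\snr\to\infty$, the regions $\mathcal{R}_{\rm TIN}(\bH)$, $\cC_{\rm OR}(\bH)$ and $\cC(\bH)$, divided by $\frac12\log\snr$, converge to the same limit.
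\end{cor}
\begin{IEEEproof}[Proof of Corollary~\ref{cor:gdof}]
Put $L=\frac12\log\snr$. For each $f\in\cP$, the value $f(\bH)$ is a finite linear combination of real powers of $2^L$ with fixed coefficients. Thus every sequence of SNRs tending to infinity is regular, with the same $\nu$. Part 1) of Theorem~\ref{thm:high} gives the limit of the largest region. Part 2), Lemma~\ref{lem:fano} and \eqref{eq:incl} give the same limit for the other two.
\end{IEEEproof}

The capacity depends on the arithmetic of the gains \cite{eo}, but only through a bounded amount of it.

\begin{cor}[Finitely many polynomials suffice]\label{cor:finite}
For every $K$, $M$ and $\eps>0$ there is an integer $k$ with the following property. Let $L\ge k$ and $\|\bH\|,\|\bH'\|\le2^L$. Suppose that
\begin{align}
\left|\log\frac{|f(\bH)|+2^{-kL}}{|f(\bH')|+2^{-kL}}\right|\le\frac Lk\label{eq:test}
\end{align}
for every $f\in\cP$ whose degree and coefficients are at most $k$ in modulus. Then $d_{\rm H}(\cC(\bH),\cC(\bH'))\le\eps L$.
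\end{cor}
\begin{IEEEproof}[Proof of Corollary~\ref{cor:finite}]
Otherwise there is a counterexample $(\bH_k,\bH'_k,L_k)$ for every $k$. Pass to a subsequence along which both $(\bH_k,L_k)$ and $(\bH'_k,L_k)$ are regular. For a fixed $f$, the quantity $L_k^{-1}\log(|f(\bH_k)|+2^{-kL_k})$ tends to the exponent of $f$, whether it is finite or not, and likewise for $\bH'_k$. By \eqref{eq:test} the two sequences have the same exponents. By Theorem~\ref{thm:high} their normalized capacity regions have the same limit, which is a contradiction.
\end{IEEEproof}

\section{Finite SNR Performance}\label{sec:finite}
The losses in the previous section are small compared with the strongest link of the network. This says little about a user whose rate is much lower, or about a channel whose cross links are much stronger than its direct links. The main result of the paper has no such limitation.

\begin{thm}\label{thm:main}
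For every $K$, $M$ and $\eps\in(0,1)$ there is a constant $c=c(K,M,\eps)$ with the following property. For every matrix $\bH$ and every $R\in\cC(\bH)$ there is a code of block length one, with error probability at most $\eps$, whose rates satisfy
\begin{align}
r_i\ge(1-\eps)R_i-c,\qquad i\in[1:K].\label{eq:main}
\end{align}
The code can be taken to be a modulation, so that it meets the power constraint with every symbol.
\end{thm}

\begin{cor}\label{cor:tin}
For every $K$, $M$ and $\eps\in(0,1)$ there is a constant $c'$ such that, for every $\bH$ and every $R\in\cC(\bH)$,
\[
\Big(\big[(1-\eps)R_i-c'\big]^+\Big)_{i\in[1:K]}\in\mathcal{R}_{\rm TIN}(\bH)\subseteq\cC_{\rm OR}(\bH).
\]
\end{cor}
\begin{IEEEproof}[Proof of Corollary~\ref{cor:tin}]
Apply Theorem~\ref{thm:main} with $\eps/2$ and use uniform messages as inputs. Fano's inequality gives $I(X_i;Y_i)\ge(1-\eps/2)r_i-1\ge(1-\eps)R_i-c(K,M,\eps/2)-1$.
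\end{IEEEproof}

We prove Theorem~\ref{thm:main} in two steps. We first remove the bound on the gains, and then combine groups of users whose rates have different orders of magnitude.

\subsection{Links of Arbitrary Strength}
The idea is that a very strong link is harmless. A perturbation of the constellation that no other link can see is enough to make the transmitted symbol readable through it.

\begin{prop}\label{prop:scale}
Let $\bH_t$ be arbitrary matrices, $R_t\in\cC(\bH_t)$ and $S\subseteq[1:K]$. Suppose that $L_t\to\infty$ and $R_{i,t}\le L_t$ for $i\in S$. Then along a subsequence there is a reliable sequence of modulations for $S$ with $r_{i,t}=R_{i,t}+o(L_t)$, $i\in S$.
\end{prop}
\begin{IEEEproof}[Proof of Proposition~\ref{prop:scale}]
Along a subsequence, and for some constant $a\ge1$, each block $\bH_{ij}$ with $i,j\in S$ is of one of two kinds. It is \emph{moderate} if $\|\bH_{ij}\|\le2^{aL}$ for all $t$, and \emph{huge} if $L^{-1}\log\|\bH_{ij}\|\to\infty$.

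Let $S'$ be the set of users in $S$ whose direct block is moderate. Let $\bH'$ be the channel formed by the users in $S'$, with its huge blocks set to zero. By F2), $(R_i)_{i\in S'}\in\cC(\bH')$. Along a further subsequence, $(\bH',L)$ is regular and the ratios $R_i/L$ converge. Theorem~\ref{thm:high} then gives $(\rho_t,\eta_t)$-separated modulations for $\bH'$ with $\rho_t\to\infty$, $\eta_t\to0$, rates $R_i+o(L)$ and vanishing amplitudes. We may assume that $\rho_t\le2^L$. If $S'$ is empty, take $\rho_t=2^L$ and $\eta_t=0$.

Give each user $j\in S\setminus S'$ a set of $\lceil2^{R_j}\rceil$ messages, all mapped to zero. Call a tuple good if its $S'$-part is good. Now, for every $j\in S$ and every message $m_j$, add to $x_j(m_j)$ an independent vector $\zeta_j(m_j)$ that is uniform on $[0,2^{-aL}]^M$. The amplitude constraint still holds for large $t$.

Consider the true channel, a receiver $i\in S$, and two good tuples $m,m'$ with $m_i\ne m'_i$. There are two cases.

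\paragraph{$m_j\ne m'_j$ for some $j$ such that $\bH_{ij}$ is huge}
One coordinate of $y_i(m)-y_i(m')$ contains an entry of $\zeta_j(m_j)$ multiplied by $\pm\|\bH_{ij}\|$, and this entry is independent of the other terms. Hence
\[
\mathbb{P}\big[\|y_i(m)-y_i(m')\|<\rho_t\big]\le\frac{2\rho_t\,2^{aL}}{\|\bH_{ij}\|}.
\]
There are only $2^{O(L)}$ triples $(i,m,m')$. Since the block is huge, the union bound tends to zero. For large $t$ we can therefore fix the perturbations so that none of these events occurs.

\paragraph{$m_j=m'_j$ for every $j$ such that $\bH_{ij}$ is huge}
Then $\bH_{ii}$ is moderate, so $i\in S'$, and the huge blocks do not contribute to $y_i(m)-y_i(m')$. Through the moderate blocks, the perturbations contribute at most $KM$. What remains is the corresponding difference on the channel $\bH'$. Thus $\|y_i(m)-y_i(m')\|\ge\rho_t-KM$.

The perturbed modulations are $(\rho_t-KM,\eta_t)$-separated, as required.
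\end{IEEEproof}

\subsection{Rates of Different Orders}
The next lemma lets two groups of users share the channel. The first group keeps its rates. The second pays a price proportional to the total rate of the first, whatever the gains between them.

\begin{lem}\label{lem:merge}
There is a constant $C$, depending only on $K$, with the following property. Let $S$ and $T$ be disjoint sets of users, each with a $(\rho,\eta)$-separated modulation, and let $N:=\prod_{j\in S}|\cM_j|$. Suppose that
\[
N_j:=\big\lfloor\eta\,(2N)^{-C}|\cM_j|\big\rfloor\ge1,\qquad j\in T.
\]
Then $S\cup T$ has a $\big(\rho/(8M),(K+2)\eta\big)$-separated modulation in which user $j$ has $|\cM_j|$ messages if $j\in S$, and $N_j$ messages if $j\in T$.
\end{lem}
\begin{IEEEproof}[Proof of Lemma~\ref{lem:merge}]
See Appendix~\ref{app:merge}.
\end{IEEEproof}

\subsection{Proof of the Main Result}
\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
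Suppose that the claim fails for some $K$, $M$ and $\eps$. Then for every integer $t$ there are $\bH_t$ and $R_t\in\cC(\bH_t)$ for which no modulation with error probability at most $\eps$ satisfies \eqref{eq:main} with $c=t$.

Pass to a subsequence along which each $R_{i,t}$ is either bounded or tends to infinity, and along which the ratio of any two unbounded rates converges in $[0,\infty]$. Group the unbounded users into classes $S_1,\ldots,S_G$, putting two users in the same class when the limit of their ratio is finite and positive. With $L^{(g)}_t:=\max_{i\in S_g}R_{i,t}$, order the classes so that $L_t^{(g-1)}=o(L_t^{(g)})$.

Apply Proposition~\ref{prop:scale} to each class in turn. Along a common subsequence, class $g$ has $(\rho_t,\eta_t)$-separated modulations with rates $R_{i,t}+o(L_t^{(g)})$, where $\rho_t\to\infty$ and $\eta_t\to0$. We may take the same $\rho_t$ and $\eta_t$ for all classes, and we may enlarge $\eta_t$ so that $\eta_t\ge1/L_t^{(1)}$.

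For $g=2,\ldots,G$, apply Lemma~\ref{lem:merge} with $S=S_1\cup\cdots\cup S_{g-1}$ and $T=S_g$, using the separation parameters produced by the previous step. At this step $\log N=O(L_t^{(g-1)})$. Each user in $S_g$ therefore loses at most
\[
\log(1/\eta_t)+C\log(2N)+1=o(L_t^{(g)})
\]
bits, and the condition $N_j\ge1$ holds for large $t$. The earlier classes lose nothing, and $\rho_t$ and $\eta_t$ change by constant factors.

We obtain a reliable sequence of modulations for the unbounded users, with $r_{i,t}=(1-o(1))R_{i,t}$. Give each remaining user a single message, mapped to zero. For large $t$, the error probability is at most $\eps$ by Lemma~\ref{lem:fano}, and \eqref{eq:main} holds with $c=t$ for all users. This is a contradiction.
\end{IEEEproof}

\section{Conclusion}\label{sec:concl}
We showed that in every Gaussian interference channel, knowledge of the interfering codebooks is worth at most an arbitrarily small fraction of each user's rate, plus a constant that does not depend on the gains. The same is true of time sharing, and of coding over more than one channel use when a small fixed error probability is allowed. The reason is that a constellation with many points has room for an entire block code, together with its interference alignment. An oblivious receiver needs to know the interfering constellations, but not the outer codes that use them.

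The result has three limitations. First, Theorem~\ref{thm:main} is proved by compactness and gives no numerical value for $c$. Second, it is not a constant gap result, since we do not claim that the factor $1-\eps$ can be removed. Third, the region $\cD(\nu)$ is described through the capacity regions of finite deterministic channels, and not in closed form. Bounding the growth of $c(K,M,\eps)$ as $\eps\to0$ is a natural next step.

\appendices

\section{Proof of Lemma~\ref{lem:sep}}\label{app:sep}
Choose the $\theta_{s,\tau}$ independently and uniformly in $[0,1]$. We treat the two parts together. In part 1) put $\lambda_0=0$ and $\Xi=\Psi$, and in part 2) put $\lambda_0=-A$ and $\Xi=\Phi$. In both cases all slots have level larger than $\lambda_0$, and there are at most $w'$ basis polynomials.

Call the largest level at which $\Delta$ is nonzero its \emph{top level}. We must show that $|\Xi(\Delta)|\ge2^{(\lambda_0+\delta)L}$ whenever the top level $\lambda$ exceeds $\lambda_0+3\eps$. There are finitely many possible values of $\lambda$, and they do not depend on $t$. Fix one of them.

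For each basis polynomial the levels are spaced by $\delta$, so at most $(\lambda-\lambda_0)/\delta+1$ of them lie in $(\lambda_0,\lambda]$. By \eqref{eq:kappa}, the number of arrays with top level $\lambda$ is at most
\begin{align}
(4BQ+1)^{\ell w'((\lambda-\lambda_0)/\delta+1)}\le2^{(1-\eps)(\lambda-\lambda_0+\delta)L}.\label{eq:count}
\end{align}

Fix such an array, and a pair $(s,\tau)$ at which it has a nonzero entry of level $\lambda$. The coefficient of $\theta_{s,\tau}$ in $\Xi(\Delta)$ is $2^{sL}f(\bH)$, where $f$ is the combination of basis polynomials whose coefficients are the entries of $\Delta$ at $(s,\tau)$. Because the basis is adapted, $s+\nu(f)=\lambda$.

The coefficients of $f$ are bounded by $2BQ$, so $f$ belongs to a finite set that does not depend on $t$. By \eqref{eq:nu}, $2^{sL}|f(\bH)|=2^{(\lambda+o(1))L}$ uniformly in $\Delta$. Conditioning on all the other multipliers, we get
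\begin{align}
\mathbb{P}\big[|\Xi(\Delta)|<2^{(\lambda_0+\delta)L}\big]\le2^{(\lambda_0+\delta-\lambda+o(1))L}.\label{eq:prob}
\end{align}
The product of \eqref{eq:count} and \eqref{eq:prob} is at most
\[
2^{(-\eps(\lambda-\lambda_0)+2\delta+o(1))L}\le2^{(-\delta+o(1))L},
\]
since $\eps(\lambda-\lambda_0)>3\eps^2=3\delta$. A union bound over $\lambda$ and over the two parts shows that the required properties hold with probability tending to one.

\section{Proof of Lemma~\ref{lem:merge}}\label{app:merge}
Let $\cG_S$ and $\cG_T$ be the two sets of good tuples. Write $m=(m_S,m_T)$ for a tuple of all the messages, and $y_i(m)$ for the noiseless output when both groups transmit.

\subsection*{STEP 1 (protecting the receivers in $S$)}
Let $\mathcal{F}$ be the set of the vectors
\[
\sum_{j\in S}\bH_{ij}\big(x_j(m_j)-x_j(m'_j)\big),\qquad i\in S,\quad m_S,m'_S\in\cG_S,\quad m_i\ne m'_i .
\]
It has at most $KN^2$ elements, each of norm at least $\rho$.

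Let $\omega$ be uniform on $[0,1/\rho]^M$ and let $d\in\mathcal{F}$. Given all coordinates of $\omega$ except one at which $d$ is largest in modulus, $\omega\cdot d$ is uniform on an interval of length at least one. Hence $\langle\omega\cdot d\rangle\ge1/4$ with probability at least $1/4$.

Take $J:=\lceil3\log(2KN^2)\rceil$ independent copies of $\omega$. Since $KN^2(3/4)^J\le1/2$, we can fix $\omega_1,\ldots,\omega_J\in[0,1/\rho]^M$ such that each $d\in\mathcal{F}$ has $\langle\omega_l\cdot d\rangle\ge1/4$ for some $l$.

For $j\in T$, define the \emph{color} of a message $m_j$ as the list of the residues
\[
\big\lfloor8K\,\omega_l\cdot\bH_{ij}x_j(m_j)\big\rfloor\bmod 8K,\qquad l\in[1:J],\ i\in S.
\]
There are at most $\Gamma:=(8K)^{KJ}$ colors. We choose $C$, depending only on $K$, so that $N\Gamma\le(2N)^C$ for all $N\ge1$.

Suppose that each user in $T$ uses messages of one color only. Let $m_S,m'_S\in\cG_S$ differ at $i\in S$. Then $y_i(m)-y_i(m')=d+d'$, where $d\in\mathcal{F}$ and $d'$ is the contribution of $T$. Each user in $T$ changes $\omega_l\cdot\bH_{ij}x_j$ by less than $1/(8K)$ modulo one, so $\langle\omega_l\cdot d'\rangle\le1/8$ for every $l$. For a suitable $l$ we therefore have
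\[
\frac18\le|\omega_l\cdot(d+d')|\le\frac M\rho\,\|d+d'\|,
\]
that is,
\begin{align}
\|y_i(m)-y_i(m')\|\ge\frac{\rho}{8M}.\label{eq:Ssep}
\end{align}

\subsection*{STEP 2 (protecting the receivers in $T$)}
For $i\in T$ and a tuple $m$, define the list
\[
\Lambda_i(m):=\big\{m'_i:\ m'=(m'_S,m'_T),\ m'_T\in\cG_T,\ \|y_i(m')-y_i(m)\|<\rho/2\big\}.
\]
Two tuples that occur in this definition and have the same $S$-part give outputs at distance less than $\rho$. By the separation of the modulation for $T$, they have the same $i$th message. Hence $|\Lambda_i(m)|\le N$.

Independently for each $j\in T$, choose a color class with probability proportional to its size. Then draw $\pi_j(1),\ldots,\pi_j(N_j)$ independently and uniformly from that class. The new message set of user $j$ is $[1:N_j]$, and the new mapper is $x_j\circ\pi_j$. A new tuple $(m_S,(a_j)_{j\in T})$ corresponds to the old tuple $m$ with $m_j=\pi_j(a_j)$. Declare it good if
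\begin{enumerate}
\item $m_S\in\cG_S$;
\item $m_T\in\cG_T$; and
\item $\pi_i(a')\notin\Lambda_i(m)$ for all $i\in T$ and all $a'\ne a_i$.
\end{enumerate}

Condition 1) fails for at most a fraction $\eta$ of the new tuples. For a fixed new tuple, $m_T$ is uniform over all old tuples of $T$, so condition 2) fails with probability at most $\eta$.

Given $m$, the message $\pi_i(a')$ is uniform on the color class of $m_i$. It lies in $\Lambda_i(m)$ with probability at most $N$ divided by the size of that class. The reciprocal of this size has expectation at most $\Gamma/|\cM_i|$. Thus, for each $i\in T$, condition 3) fails with probability at most $N_iN\Gamma/|\cM_i|\le\eta$.

Consequently we can fix the maps $\pi_j$ so that at least a fraction $1-(K+2)\eta$ of the new tuples is good.

It remains to check the separation. If two good new tuples differ at $i\in S$, then \eqref{eq:Ssep} applies. Suppose that they differ at $i\in T$, and let $m$ and $m'$ be the corresponding old tuples. Condition 3) for the first gives $m'_i\notin\Lambda_i(m)$, and condition 2) for the second gives $m'_T\in\cG_T$. By the definition of $\Lambda_i(m)$, we have $\|y_i(m')-y_i(m)\|\ge\rho/2\ge\rho/(8M)$. This proves the lemma.

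\end{document}
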